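\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}

\title[The essential minimum and the height of the curve]{The essential minimum in a power of an elliptic curve and the height of the curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a subvariety of a power of an elliptic curve $E$. Suppose that $V$ has codimension $k\ge1$ in the smallest translate $H$ of an abelian subvariety which contains it. We prove that the essential minimum of $V$ is at least
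$$c\left(\frac{\deg H}{\deg V}\right)^{1/k}\left(1+\frac{h(E)}{(\deg V)^{1/k}}\right),$$
where $c>0$ depends only on $\dim H$. The term containing the height of $E$ persists over function fields. In positive characteristic, its dependence on $\deg V$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Except in the appendix, we work over $\overline\Q$. Subvarieties are irreducible. Let $\cL$ be a symmetric ample line bundle on an abelian variety, and let $h_\cL$ be its N\'eron--Tate height. The degree of a subvariety $X$ is $\deg_\cL X=\cL^{\dim X}\cdot X$. Its \emph{essential minimum} $\mu_\cL(X)$ is the infimum of the reals $\theta$ for which the points with $h_\cL\le\theta$ are Zariski dense in $X$. A \emph{translate} is a translate of an abelian subvariety. We call $X$ \emph{transverse} in a translate $H$ if $H$ is the smallest translate containing $X$.

Let $E$ be an elliptic curve and let $h(E)$ be the Weil height of its $j$-invariant. We write $\cO$ for the line bundle of the origin of $E$, and $\cO_N$ for the product polarization of $E^N$.

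By the theorem of Ullmo \cite{Ul} and Zhang \cite{Zh98}, a variety which is not a translate has positive essential minimum. Two kinds of quantitative versions are known for $E^N$.

Those of the first kind are nearly optimal in the degree, for a fixed curve $E$. Galateau \cite{Gal} treated the varieties transverse in $E^N$. From his result, Viada \cite[Theorem 1.2]{Via} deduced that
\begin{equation}\label{viada}
\mu_{\cO_N}(V)\ge c(E,N,\eta)\,\frac{(\deg_{\cO_N}H)^{\frac1k-\eta}}{(\deg_{\cO_N}V)^{\frac1k+\eta}}
\end{equation}
for every $\eta>0$ and every $V$ transverse of codimension $k\geq1$ in a translate $H$. Checcoli, Veneziano and Viada \cite{CVV} extended this to abelian varieties with a positive density of ordinary primes.

Those of the second kind grow linearly with $h(E)$. David and Philippon \cite{DP} proved such a bound, with a weaker dependence on the degree. The gap principles of Gao, Ge and K\"uhne \cite{GGK} and of Lin, Lu and Yap \cite{LLY} cover general abelian varieties, but their dependence on the degree is not explicit. At the end of \cite{Via} it is pointed out that the bound of \cite{DP} is too weak in the degree to be made functorial by the method of that paper.

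We prove a functorial bound which combines the two kinds. A polarization of $E^n$ corresponds to a hermitian matrix with entries in $\End(E)$. We call it \emph{real} if the entries lie in $\Z$. This always holds when $E$ has no complex multiplication.

\begin{thm}\label{uno}
Let $\cL$ be a symmetric ample line bundle on $E^n$ defining a real polarization. Let $V$ be transverse in $E^n$, and let $W\supset V$ be a subvariety of codimension $k\ge1$. Let $B$ be an abelian subvariety of codimension $k$ of least degree. Then
$$\mu_\cL(V)\ge c_1(n)\left(\frac{\deg_\cL E^n}{\deg_\cL W}\right)^{\frac1k}\left(1+h(E)\left(\frac{\deg_\cL B}{\deg_\cL W}\right)^{\frac1k}\right),$$
where $c_1(n)>0$ is effective and depends only on $n$.
\end{thm}

Our main result holds for every elliptic curve and every translate.

\begin{thm}\label{due}
Let $H\subset E^N$ be a translate of dimension $n$, and let $V$ be transverse in $H$. Let $W$ be a subvariety of $H$ of codimension $k\ge1$ which contains $V$. Then
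$$\mu_{\cO_N}(V)\ge c_2(n)\left(\frac{\deg_{\cO_N}H}{\deg_{\cO_N}W}\right)^{\frac1k}\left(1+\frac{h(E)}{(\deg_{\cO_N}W)^{1/k}}\right),$$
where $c_2(n)>0$ depends only on $n$.
\end{thm}

For $W=V$, this improves \eqref{viada} in three ways. The $\eta$ disappears, the constant no longer depends on $E$ and $N$, and $h(E)$ appears in the numerator. The last point is the main one: the factor $h(E)$ comes with the power $2/k$ of $\deg V$, which decreases with the codimension. For $k=1$, the theorem gives a bound in terms of the obstruction index of $V$ in $H$. The constant is effective if $H$ is a translate of a subgroup defined by equations with integer coefficients. In the remaining case we use Siegel's theorem on class numbers.

We do not know whether the exponent $2/k$ can be lowered to $1/k+\eta$ over $\overline\Q$. In the appendix we show that the term containing $h(E)$ is also a lower bound over function fields, and that $2/k$ is optimal in positive characteristic. An improvement must therefore use the characteristic.

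The proof rests on the following fact, Theorem \ref{main}. At an archimedean place we regard $V$ as a subset of a complex torus. At a place of bad reduction we regard its tropicalization as a subset of a real torus. If $V$ has small essential minimum, then it passes close to half of the points of these tori, on average over the places. A variety $W$ of small degree cannot do so.

Several ideas come from earlier work. The use of the arithmetic Hodge index theorem to bound the height of a curve by an energy goes back to Zhang \cite{Zh93,Zh95}; see also \cite{CL}, and \cite{Wi} for self-products of curves. Canonical measures on a self-product are compared in \cite{Ul,Zh98}. Tropical geometry was brought to the Bogomolov problem by Gubler \cite{Gu}.

Section \ref{prelim} fixes the notation. In section \ref{curve} we replace $V$ by a curve. In sections \ref{measures} and \ref{equi} we show that the canonical measures of this curve are close to the Haar measure, and we prove Theorem \ref{main}. In section \ref{concl} we deduce Theorems \ref{uno} and \ref{due}, using a technical estimate proved in section \ref{theta}.

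\section{Preliminaries}\label{prelim}

The symbols $\ll$ and $\gg$ involve absolute constants, unless a subscript indicates otherwise. Tensor products of metrized line bundles are written additively.

\subsection{Basic relations of heights}
Let $K$ be a totally imaginary number field over which all our objects are defined, including the endomorphisms of $E$. We enlarge it when convenient. For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\Q$, and put $w_v=[K_v:\Q_v]/[K:\Q]$. We use adelic line bundles in the sense of \cite{Zh95}, with intersection numbers divided by $[K:\Q]$. Intersection numbers of nef adelic line bundles are non-negative.

A symmetric line bundle $\cL$ on an abelian variety has a canonical metric, and $\bar\cL$ is nef when $\cL$ is nef. For $\cL$ ample we put
$$\hh(X)=\frac{\bar\cL^{\dim X+1}\cdot X}{\deg_\cL X}.$$
Zhang's inequality \cite[Theorem 1.10]{Zh95} gives
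\begin{equation}\label{zhang}
\hh(X)\le(\dim X+1)\,\mu_\cL(X).
\end{equation}

We need two cases of the arithmetic Hodge index theorem.

\begin{thm}[{\cite[Theorem 1.3]{YZ}}]\label{hodge}
Let $\bar D$ be an integrable adelic line bundle on a smooth projective variety $X$.
\begin{enumerate}
\item If $X$ is a curve and $\deg D=0$, then $\bar D^2\le0$.
\item If $X$ is a surface, $\bar P$ is nef, $P$ is big and $D\cdot P=0$, then $\bar D^2\cdot\bar P\le0$.
\end{enumerate}
\end{thm}

We use this with real coefficients, inside a finite dimensional space of integrable bundles. In (2) it is then enough that $\bar P$ is a limit of nef $\Q$-bundles and that $P$ is not numerically trivial. Indeed, fix a nef $\bar A$ with $A$ ample. Approximate $\bar D$ and $\bar P$ by $\Q$-bundles $\bar D'$ and $\bar P'$, with $\bar P'$ nef and $P'$ ample. Then apply (2) to $\bar D'-\frac{D'\cdot P'}{A\cdot P'}\bar A$ and pass to the limit.

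\subsection{Morphisms and local tori}
Until the end of section \ref{equi}, $H$ is an abelian subvariety of dimension $n\ge2$ of a power of $E$, and $\cL$ is any symmetric ample line bundle on $H$.

The space $\cM=\Hom(H,E)\otimes\R$ has dimension $n$ over the field $\End(E)\otimes\R$. The quadratic map $u\mapsto\bar M_u=u^*\bar\cO$ extends from $\Hom(H,E)$ to $\cM$, and every $\bar M_u$ is a limit of nef $\Q$-bundles. Symmetric $\R$-line bundles on $H$ correspond to hermitian forms on the dual of $\cM$, with $M_u$ corresponding to $|u|^2$.

We may assume that $E$ has good or split multiplicative reduction everywhere. Let $S$ consist of the archimedean places and the places of bad reduction. For $v\in S$ write
$$E(\C_v)=\C_v^*/q_v^\Z,\qquad \ell_v=-\log|q_v|_v>0.$$
At an archimedean place we take $q_v=e^{2\pi i\tau}$ with $\tau$ in the usual fundamental domain, so that $\ell_v\ge\pi\sqrt3$. The $q$-expansion of $j$ gives
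\begin{equation}\label{hE}
h(E)\ll\sum_{v\in S}w_v\ell_v.
\end{equation}

We attach a compact torus $T_v$ to each $v\in S$. Let $z$ be the coordinate of $\C_v^*$.
\begin{itemize}
\item[-] If $v$ is archimedean, put $\zeta=-\ell_v^{-1/2}\log z$ and $T_v=H(\C_v)$.
\item[-] If $v$ is finite, put $\zeta=-\ell_v^{-1/2}\log|z|_v$. In this case $\End(E)=\Z$, so $H\cong E^n$. We put $T_v=(\R/\ell_v^{1/2}\Z)^n$, and we map $H(\C_v)$ to $T_v$ by applying $\zeta$ to each coordinate.
\end{itemize}
For $u\in\Hom(H,E)$, the function $\zeta\circ u$ defines a linear form $\zeta_u$ on the universal cover of $T_v$. We extend $u\mapsto\zeta_u$ linearly to $\cM$. If $\cL=\sum\lambda_aM_{u_a}$, we give $T_v$ the flat metric
\begin{equation}\label{metric}
\sum\nolimits_a\lambda_a|d\zeta_{u_a}|^2,
\end{equation}
which depends only on $\cL$. Haar measures have total mass $1$.

\begin{defi}
For a subvariety $X\subset H$ and $v\in S$, let $r_v(X)$ be the infimum of the $r>0$ such that the $r$-neighbourhood of the image of $X(\C_v)$ in $T_v$ has Haar measure at least $1/2$.
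\end{defi}

If $X\subset Y$, then $r_v(Y)\le r_v(X)$. The sum in the next statement is unchanged by finite extensions of $K$.

\begin{thm}\label{main}
If $V\ne H$ is transverse in $H$, then
$$\sum_{v\in S}w_v\,r_v(V)^2\ll n^{10}\mu_\cL(V).$$
\end{thm}

\subsection{Basic relations of measures}
We recall the potential theory of a smooth projective curve $C$ with a morphism $f:C\to H$; see \cite{Zh93} and \cite{CL}.

For archimedean $v$, put $\Gamma_v=C(\C_v)$. A prime denotes the derivative in a local holomorphic coordinate, and $d\sigma$ is the Lebesgue measure of that coordinate divided by $2\pi$.

For finite $v\in S$, let $\Gamma_v$ be a skeleton of the Berkovich curve of $C$ over $\C_v$, through which the map to $T_v$ factors. A prime denotes the derivative in the arc length, and $d\sigma$ is the length measure. The functions $\zeta_u$ are harmonic on $\Gamma_v$: they are linear on the edges, and their outgoing slopes sum to zero at each vertex. The image of $\Gamma_v$ in $T_v$ lies in the closure of the image of $C(\C_v)$.

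The canonical metric of $\cO$ has local potential $(\log|z|_v)^2/2\ell_v$. Hence, at every $v\in S$,
\begin{equation}\label{curv}
c_1(f^*\bar M_u)=|\zeta_u'|^2\,d\sigma.
\end{equation}
Let $g=(g_v)_{v\in S}$ be a family of continuous functions on the $\Gamma_v$, smooth away from the vertices. Let $\bar O(g)$ be the trivial bundle with $\|1\|_v=e^{-g_v}$. It is integrable, and
\begin{equation}\label{vertical}
\bar O(g)\cdot\bar D=\sum_vw_v\int g_v\,c_1(\bar D),\qquad
\bar O(g)^2=-\sum_vw_v\int|dg_v|^2\,d\sigma.
\end{equation}

\section{The reduction to a curve}\label{curve}

\begin{lem}\label{ample}
Let $X$ be transverse in $H$, of dimension $d\ge2$. If the support $Y$ of an effective ample divisor on $X$ is irreducible, then $Y$ is transverse in $H$.
\end{lem}

\begin{proof}
Let $D$ be the divisor. Suppose that a quotient map $\pi:H\to H/H'$ contracts $Y$ to a point, and let $A$ be ample on $H/H'$. Then $\pi^*A\cdot D^{d-2}\cdot Y=0$, so $\pi^*A\cdot D^{d-1}\cdot X=0$. Hence $\pi(X)$ is a point, and $H'=H$.
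\end{proof}

\begin{propo}\label{cut}
Let $V\ne H$ be transverse in $H$, and let $\varepsilon>0$. Then $V$ contains a curve $C$, transverse in $H$, with $\hh(C)\le n\mu_\cL(V)+\varepsilon$.
\end{propo}

\begin{proof}
By \eqref{zhang}, $\hh(V)\le n\mu_\cL(V)$. By induction, it suffices to show that a transverse $X$ of dimension $d\ge2$ contains a transverse $Y$ of dimension $d-1$ with $\hh(Y)\le\hh(X)+\varepsilon/n$.

Fix a basis $(s_i)$ of the sections of $\cL^{\otimes3}$ on $H$. For an integer $p\ge1$ and roots of unity $\xi_i$, consider the section $s=[p]^*\sum\xi_is_i$ of $\cL^{\otimes3p^2}$. Tuples of roots of unity are Zariski dense. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, we can choose them so that the divisor of $s$ on $X$ is a positive multiple of an irreducible $Y$. This $Y$ is transverse by Lemma \ref{ample}.

The canonical metrics are compatible with $[p]$. So $\sum_vw_v\log\sup\|s\|_v\le c_0$, with $c_0$ independent of $p$ and of the $\xi_i$. The induction formula for heights gives
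\begin{align*}
\bar\cL^d\cdot\mathrm{div}(s_{|X})&=3p^2\,\bar\cL^{d+1}\cdot X+\sum_vw_v\int_{X_v^{\rm an}}\log\|s\|_v\,c_1(\bar\cL)^d\\
&\le(3p^2\hh(X)+c_0)\deg_\cL X.
\end{align*}
The divisor has degree $3p^2\deg_\cL X$. Thus $\hh(Y)\le\hh(X)+c_0/3p^2$, and we take $p$ large.
\end{proof}

\section{An inequality for the canonical measures}\label{measures}

Let $f:C\to H$ be the normalization of a transverse curve. We write $\hh(C)$ and $r_v(C)$ for the invariants of its image, and we omit $f^*$ from the notation.

The degree of $M_u$ on $C$ is a hermitian form in $u\in\cM$. By transversality it takes positive integer values on $\Hom(H,E)\setminus\{0\}$, so it is positive definite. We choose an orthonormal basis $u_1,\dots,u_n$ which diagonalizes $\cL$. Writing $\bar M_a=\bar M_{u_a}$ and $\zeta_a=\zeta_{u_a}$, we have
$$\bar\cL=\sum\nolimits_a\lambda_a\bar M_a,\qquad\lambda_1\ge\dots\ge\lambda_n>0,\qquad\deg M_a=1.$$

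Let $v\in S$. The $\zeta_a$ are coordinates on the universal cover of $T_v$. They are complex if $v$ is archimedean, and real otherwise. In the first case put $\partial_a=2\,\partial/\partial\zeta_a$ and $\bar\partial_a=2\,\partial/\partial\bar\zeta_a$. In the second put $\partial_a=\bar\partial_a=\partial/\partial\zeta_a$. Thus $\partial_a\bar\partial_a$ is always the Laplacian in $\zeta_a$.

For a smooth real function $\psi$ on $T_v$, let $\|\nabla\psi\|$ be the supremum of the norm of its gradient for the auxiliary metric $\sum|d\zeta_a|^2$. We define measures
$$\nu_{ab}=\zeta_a'\,\overline{\zeta_b'}\,d\sigma$$
on $\Gamma_v$, and we use the same symbols for their images on $T_v$.

\begin{lem}\label{basic}
The following hold.
\begin{enumerate}
\item Each $\nu_{aa}$ is a probability measure. For $a\ne b$, $\nu_{ab}$ has total mass $0$ and total variation at most $1$.
\item For every $a$, we have $\sum_b\bar\partial_b\nu_{ab}=0$ as distributions on $T_v$.
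\item For every smooth real $\psi$ on $T_v$, we have $\int_{\Gamma_v}|d\psi|^2d\sigma\le n\|\nabla\psi\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Formula \eqref{curv} for $u_a$ shows that $\nu_{aa}$ has mass $1$. The Cauchy--Schwarz inequality then bounds the total variation of $\nu_{ab}$. The same formula for $u_a+u_b$ shows that the mass of $\nu_{ab}$ has real part $0$. If $E$ has complex multiplication, we use $u_a+iu_b$ for the imaginary part.

Otherwise the mass is real. This is clear for finite $v$. For archimedean $v$ and non-zero $u,u'\in\Hom(H,E)$, we have
$$\int_{\Gamma_v} d\zeta_u\wedge d\bar\zeta_{u'}=\int_{E(\C)}\big((u'f)_*(uf)^*d\zeta\big)\wedge d\bar\zeta .$$
The correspondence $(u'f)_*(uf)^*$ acts on $d\zeta$ through an endomorphism of $E$, hence by an integer.

(2) We must show that $\int\sum_b(\bar\partial_b\psi)\,\overline{\zeta_b'}\,\zeta_a'\,d\sigma=0$ for all smooth $\psi$. At an archimedean place, this integral is a multiple of $\int d\psi\wedge d\zeta_a$, which vanishes by Stokes' formula. At a finite place it equals $\int\psi'\zeta_a'\,d\sigma$, which vanishes because $\zeta_a$ is harmonic.

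(3) On $\Gamma_v$ we have $|d\psi|^2\le\|\nabla\psi\|^2\sum_a|\zeta_a'|^2$. Now use (1).
\end{proof}

\begin{defi}\label{defe}
For $a\ne b$ and $v\in S$, put
$$e_{ab}(v)=\sup\frac{\left|\int\psi\,d\xi\right|^4}{\|\nabla\psi\|^2},$$
where $\xi\in\{\nu_{aa}-\nu_{bb},\ \nu_{ab}\}$ and $\psi:T_v\to[-1,1]$ is smooth and non-constant. Note that $e_{ab}=e_{ba}$. Put also
$$e(v)=\sum_{a<b}\lambda_b\,e_{ab}(v).$$
\end{defi}

\begin{propo}\label{energy}
We have $\sum_{v\in S}w_v\,e(v)\le34\,n^2\,\hh(C)$.
\end{propo}

\begin{proof}
Fix $a\ne b$ and put $\Psi_{ab}=\bar M_a\cdot\bar M_b$. We first show that
\begin{equation}\label{pair}
\sum_{v\in S}w_v\,e_{ab}(v)\le17\,n\,\Psi_{ab}.
\end{equation}
For each $v\in S$, choose a function $\psi_v$ as in Definition \ref{defe}.

\emph{The index theorem on $C$.} Let $\bar D$ have degree $0$. Apply Theorem \ref{hodge} (1) to $\bar D+\bar O(g)$, with $g_v=t_v\psi_v$ and $t_v\in\R$. By \eqref{vertical} and Lemma \ref{basic} (3),
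$$\sum_vw_v\Big(2t_v\int\psi_v\,c_1(\bar D)-nt_v^2\|\nabla\psi_v\|^2\Big)\le-\bar D^2.$$
The best choice of the $t_v$ gives
\begin{equation}\label{onC}
\sum_vw_v\frac{\left|\int\psi_v\,c_1(\bar D)\right|^2}{\|\nabla\psi_v\|^2}\le-n\bar D^2.
\end{equation}

Since $\bar\cO^2=0$ on $E$, the projection formula gives $\bar M_u^2=0$ on $C$ for $u\in\Hom(H,E)$. This polynomial identity extends to all $u\in\cM$. For $\bar D=\bar M_a-\bar M_b$, we get $c_1(\bar D)=\nu_{aa}-\nu_{bb}$ and $-\bar D^2=2\Psi_{ab}$.

Next define $\bar D$ by $\bar M_{u_a+tu_b}=\bar M_a+2t\bar D+t^2\bar M_b$. It has degree $0$, and $c_1(\bar D)=\nu_{ab}$ at the finite places of $S$. The coefficient of $t^2$ in $\bar M_{u_a+tu_b}^2=0$ gives $-\bar D^2=\Psi_{ab}/2$.

In these two cases the integrals in \eqref{onC} are bounded by $2$ and by $1$. So the measures $\nu_{aa}-\nu_{bb}$ contribute at most $8n\Psi_{ab}$ to \eqref{pair}. The measures $\nu_{ab}$ at the finite places contribute at most $n\Psi_{ab}/2$.

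\emph{The index theorem on $C\times C$.} At an archimedean place $\nu_{ab}$ is complex, and we need a further argument. Let $\bar P_a^\pm$ be the pull-back of $\bar M_a$ by $(x,y)\mapsto f(x)\pm f(y)$. Let $\bar Q_a=\mathrm{pr}_1^*\bar M_a+\mathrm{pr}_2^*\bar M_a$, and use the same notation for $b$. The parallelogram law gives $\bar P_a^++\bar P_a^-=2\bar Q_a$. Put
$$\bar P=\bar P_a^+,\qquad\bar D=\tfrac14(\bar P_b^+-\bar P_b^-).$$
Expanding the product, we find $\bar Q_b^2\cdot\bar Q_a=4\Psi_{ab}$. By nefness,
$$-16\,\bar D^2\cdot\bar P\le2\,\bar P_b^+\cdot\bar P_b^-\cdot\bar P\le(2\bar Q_b)^2\cdot2\bar Q_a=32\,\Psi_{ab}.$$

At an archimedean place,
$$c_1(\bar P_a^\pm)=\frac{i}{4\pi}\big(d\zeta_a(x)\pm d\zeta_a(y)\big)\wedge\big(d\bar\zeta_a(x)\pm d\bar\zeta_a(y)\big).$$
Multiplying out, we obtain
$$c_1(\bar D)\wedge c_1(\bar P)=-\tfrac12\big(\nu_{ab}\otimes\overline{\nu_{ab}}+\overline{\nu_{ab}}\otimes\nu_{ab}\big).$$
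In particular $D\cdot P=0$, by Lemma \ref{basic} (1).

Let $g_v(x,y)=-t_v\psi_v(x)\psi_v(y)$ at the archimedean places, and $g_v=0$ elsewhere. Then
$$\bar O(g)\cdot\bar D\cdot\bar P=\sum_{v|\infty}w_vt_v\Big|\int\psi_v\,d\nu_{ab}\Big|^2.$$
Since $c_1(\bar P)\le2c_1(\bar Q_a)$ and $|\psi_v|\le1$, Lemma \ref{basic} (3) gives
$$-\bar O(g)^2\cdot\bar P=\sum_{v|\infty}w_v\int\frac i\pi\,\partial g_v\wedge\bar\partial g_v\wedge c_1(\bar P)\le4n\sum_{v|\infty}w_vt_v^2\|\nabla\psi_v\|^2.$$
By Theorem \ref{hodge} (2), $(\bar D+\bar O(g))^2\cdot\bar P\le0$. The best choice of the $t_v$ now yields
$$\sum_{v|\infty}w_v\frac{\left|\int\psi_v\,d\nu_{ab}\right|^4}{\|\nabla\psi_v\|^2}\le8n\Psi_{ab}.$$
This proves \eqref{pair}.

\emph{The sum over the pairs.} On $C$, put $\bar\cL_0=\bar\cL/\deg_\cL C$ and $\Psi_a=\bar M_a\cdot\bar\cL_0\ge0$. Then $\sum\lambda_a\Psi_a=\hh(C)$ and $-(\bar M_a-\bar\cL_0)^2\le2\Psi_a$. The form $-\bar D^2$ is positive semi-definite on the bundles of degree $0$. Hence
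$$2\Psi_{ab}=-(\bar M_a-\bar M_b)^2\le4\Psi_a+4\Psi_b.$$
As $\lambda_b\le\lambda_a$ for $a<b$, it follows that
$$\sum_{a<b}\lambda_b\Psi_{ab}\le2\sum_{a<b}(\lambda_a\Psi_a+\lambda_b\Psi_b)\le2n\,\hh(C).$$
Together with \eqref{pair}, this proves the proposition.
\end{proof}

\section{The equidistribution}\label{equi}

If all the $e_{ab}(v)$ were zero, Lemma \ref{basic} (2) would force $\nu_{11}$ to be the Haar measure. We make this remark quantitative by means of the heat equation.

\begin{propo}\label{heat}
For every $v\in S$, we have $r_v(C)^2\ll n^7e(v)$.
\end{propo}

\begin{proof}
We write $e_{ab}=e_{ab}(v)$, and $\|\cdot\|_1$ for the total variation. Fix $t>0$ and put $\sigma_a=t/\lambda_a$, so that $\sigma_1\le\dots\le\sigma_n$.

For $s\ge\sigma_1$, put $s_a=\max(s,\sigma_a)$. Let $G_s$ be the centred Gaussian measure on the universal cover of $T_v$ for which the real components of the $\zeta_a$ are independent, those of $\zeta_a$ having variance $s_a$. Write $G_s=G_s'*G_s'$, where $G_s'$ has half these variances.

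Let $\xi$ be $\nu_{aa}-\nu_{bb}$ or $\nu_{ab}$, with $a\neq b$. For continuous $\phi:T_v\to[-1,1]$, the function $\psi=\phi*G_s'$ satisfies $|\psi|\le1$ and $\|\nabla\psi\|^2\le2/s$. By duality and Definition \ref{defe},
\begin{equation}\label{smooth}
\|\xi*G_s'\|_1\ll(e_{ab}/s)^{1/4}.
\end{equation}
Moreover, for all $a$ and $b$,
\begin{equation}\label{deriv}
\|\partial_a\bar\partial_bG_s'\|_1\ll(s_as_b)^{-1/2}.
\end{equation}

Away from the points $s=\sigma_a$, the heat equation reads
$$\frac{d}{ds}(\nu_{11}*G_s)=\frac12\sum_{a:\ \sigma_a<s}\partial_a\bar\partial_a\nu_{11}*G_s.$$
By Lemma \ref{basic} (2),
$$\partial_a\bar\partial_a\nu_{11}=\partial_a\bar\partial_a(\nu_{11}-\nu_{aa})-\sum_{b\ne a}\partial_a\bar\partial_b\nu_{ab}.$$
We use one factor $G_s'$ in \eqref{smooth} and the other in \eqref{deriv}. With the convention $e_{11}=0$, this gives
$$\Big\|\frac{d}{ds}(\nu_{11}*G_s)\Big\|_1\ll\sum_{a:\ \sigma_a<s}\Big(e_{1a}^{1/4}s^{-5/4}+\sum_{b\ne a}e_{ab}^{1/4}s^{-3/4}s_b^{-1/2}\Big).$$
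For all $a$ and $b$, including $a=b$, we have
$$\int_{\sigma_a}^\infty s^{-3/4}s_b^{-1/2}\,ds\le8\max(\sigma_a,\sigma_b)^{-1/4}=8\Big(\frac{\min(\lambda_a,\lambda_b)}{t}\Big)^{1/4}.$$
As $s\to\infty$, the measure $\nu_{11}*G_s$ tends to the Haar measure $\mathfrak m$. We integrate from $\sigma_1$ to $\infty$ and apply H\"older's inequality:
$$\|\nu_{11}*G_{\sigma_1}-\mathfrak m\|_1\ll\sum_{a<b}\Big(\frac{\lambda_be_{ab}}t\Big)^{1/4}\le\Big(\frac{n^6e(v)}t\Big)^{1/4}.$$
So there is an absolute constant $c_3$ such that the left side is at most $1/4$ whenever $t>c_3n^6e(v)$.

For the metric \eqref{metric}, the second moment of $G_{\sigma_1}$ is at most $2nt$. Hence $\nu_{11}*G_{\sigma_1}$ gives mass at least $3/4$ to the $\sqrt{8nt}$-neighbourhood of the image of $C$. For $t>c_3n^6e(v)$, this neighbourhood has Haar measure at least $1/2$. Thus $r_v(C)^2\le8c_3n^7e(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
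Take $C\subset V$ as in Proposition \ref{cut}. Propositions \ref{heat} and \ref{energy} give
$$\sum_vw_vr_v(V)^2\le\sum_vw_vr_v(C)^2\ll n^9\hh(C)\le n^9(n\mu_\cL(V)+\varepsilon).$$
Let $\varepsilon$ tend to $0$.
\end{proof}

\section{The proof of Theorems \ref{uno} and \ref{due}: the conclusion}\label{concl}

It remains to bound $r_v(W)$ from below. Throughout, $W$ has dimension $m\ge1$ and codimension $k=n-m\ge1$.

\begin{lem}\label{lelong}
If $v$ is archimedean, then $r_v(W)^2\gg n^{-2}(\deg_\cL H/\deg_\cL W)^{1/k}$.
\end{lem}

\begin{proof}
The K\"ahler form of $T_v$ is $2\pi c_1(\bar\cL)$. So a subvariety $X$ of dimension $j$ has volume $(2\pi)^j\deg_\cL X/j!$. Let $\tilde W$ be the preimage of $W$ in the universal cover. Take $r>r_v(W)$ and $R=(n+1)r$.

Suppose that $x$ is within distance $r$ of $\tilde W$. By Lelong's inequality, the part of $\tilde W$ in the ball of centre $x$ and radius $R$ has volume at least $\pi^m(R-r)^{2m}/m!$. Averaging over $x\in T_v$, we get
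$$\frac12\cdot\frac{\pi^m(R-r)^{2m}}{m!}\le\frac{\mathrm{vol}\,W}{\mathrm{vol}\,H}\cdot\frac{\pi^nR^{2n}}{n!}.$$
Since $(R/(R-r))^{2m}\le8$, this gives $\deg_\cL H\le16\,(R^2/2)^k\deg_\cL W$.
\end{proof}

The archimedean weights $w_v$ sum to $1$. So Theorem \ref{main} and Lemma \ref{lelong} give, for any polarization of $H$ and any transverse $V\subset W$,
\begin{equation}\label{first}
\mu_\cL(V)\gg n^{-12}\left(\frac{\deg_\cL H}{\deg_\cL W}\right)^{1/k}.
\end{equation}

To bring in $h(E)$, we need a lower bound proportional to $\ell_v$. Suppose that $H=E^n$ and that $\cL$ is diagonal, that is,
\begin{equation}\label{diag}
\cL=\bigotimes_s\mathrm{pr}_s^*\cO^{\otimes\delta_s},\qquad1\le\delta_1\le\dots\le\delta_n.
\end{equation}
Give $\R^n$ the norm $|y|^2=\sum\delta_sy_s^2$. For $v\in S$, the formula $y(z)=(-\log|z_s|_v/\ell_v)_s$ defines maps $(\C_v^*)^n\to\R^n$ and $E^n(\C_v)\to(\R/\Z)^n$. Define $\theta>0$ by
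$$\theta^k=\frac{\sqrt{\delta_1\cdots\delta_n}\,\sqrt{\delta_1\cdots\delta_m}}{\deg_\cL W}.$$
The next estimate is proved in section \ref{theta}.

\begin{propo}\label{tube}
Let $v\in S$ and $\varrho>0$. If $v$ is archimedean, assume that $\ell_v\varrho\ge n\sqrt{\delta_m}$. Then the $\varrho$-neighbourhood of $y(W(\C_v))$ in $(\R/\Z)^n$ has Haar measure at most $128^n(\varrho/\theta)^k$.
\end{propo}

\begin{lem}\label{deg}
For $\cL$ as in \eqref{diag} and every $v\in S$, we have $r_v(W)^2\gg_n\ell_v\theta^2$.
\end{lem}

\begin{proof}
The map $T_v\to(\R/\Z)^n$ induced by $y$ preserves Haar measures, and it multiplies distances by at most $\ell_v^{-1/2}$. So the neighbourhood in Proposition \ref{tube} has measure at least $1/2$ when $\varrho>\ell_v^{-1/2}r_v(W)$. For finite $v$, the lemma follows.

For archimedean $v$, we get
$$\max\big(\ell_v^{-1/2}r_v(W),\ n\sqrt{\delta_m}/\ell_v\big)\gg_n\theta.$$
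If the first entry is the larger one, we are done. Otherwise $\ell_v\theta\ll_n\sqrt{\delta_m}$. Since $\delta_m^k\le\delta_{m+1}\cdots\delta_n$, Lemma \ref{lelong} then gives
$$\ell_v\theta^2\ll_n\theta\sqrt{\delta_m}\le\left(\frac{\delta_1\cdots\delta_n}{\deg_\cL W}\right)^{1/k}\ll_nr_v(W)^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{uno}]
After an automorphism of $E^n$ in $\mathrm{GL}_n(\Z)$, the matrix of $\cL$ is reduced in the sense of Minkowski. Its diagonal entries satisfy $\delta_1\le\dots\le\delta_n$. Its quadratic form lies between two positive multiples of $\sum\delta_sy_s^2$, with factors depending only on $n$. So replacing $\cL$ by the bundle \eqref{diag} changes heights and degrees by factors bounded in terms of $n$. We may therefore assume that $\cL$ is diagonal.

By Theorem \ref{main}, Lemma \ref{deg} and \eqref{hE},
$$\mu_\cL(V)\gg_n\sum_{v\in S}w_vr_v(W)^2\gg_nh(E)\,\theta^2.$$
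We have $\deg_\cL E^n=n!\,\delta_1\cdots\delta_n$. Also $\deg_\cL B\le\deg_\cL(E^m\times0)=m!\,\delta_1\cdots\delta_m$. Hence
\begin{equation}\label{second}
\mu_\cL(V)\gg_nh(E)\left(\frac{\deg_\cL E^n\,\deg_\cL B}{(\deg_\cL W)^2}\right)^{1/k}.
\end{equation}
The theorem is the sum of \eqref{first} and \eqref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{due}]
Heights and degrees refer to $\cO_N$. Write $H=p+H_0$, where $H_0$ is an abelian subvariety and $p$ lies in its orthogonal complement. For $x\in H_0$ we have $h(p+x)=h(p)+h(x)\ge h(x)$. So $\mu(V)\ge\mu(V-p)$, and we may assume that $H=H_0$.

Suppose first that the tangent space $U\subset\C^N$ of $H$ is defined over $\Q$. A basis of $U\cap\Z^N$ gives an isomorphism $E^n\to H$, and $\cO_N$ pulls back to a real polarization. Theorem \ref{uno} gives the result, because $\deg B\ge1$.

Otherwise $E$ has complex multiplication, by an order of discriminant $\Delta$. In view of \eqref{first}, it suffices to show that $h(E)\ll_n(\deg W)^{1/k}$.

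Let $\Pi$ be the orthogonal projector onto $U$, and let $e\le\deg H$ be the exponent of the induced polarization of $H$. The matrix $e\Pi$ represents the norm endomorphism of $H$ \cite[\S5.3]{BL}, so its entries lie in $\End(E)$. They have absolute value at most $e$, and one of them is not real. Therefore $\sqrt{|\Delta|}\le2\deg H$.

The variety $W$ is transverse in $H$. Cutting it by general divisors of $\cO_N^{\otimes3}$ and using Lemma \ref{ample}, we find a transverse curve $C$ with $\deg C\le3^{m-1}\deg W$. The sum map $C^n\to H$ is surjective. The pull-back of $\cO_N$ by this map is bounded by $n$ times the product polarization, in the sense that the difference is nef. So $\deg H\le n^nn!\,(\deg C)^n$, and $|\Delta|\ll_n(\deg W)^{2n}$.

Finally, Siegel's theorem implies $h(E)\ll_\varepsilon|\Delta|^\varepsilon$ for every $\varepsilon>0$; see \cite[\S4]{HP}. The choice $\varepsilon=1/2n^2$ gives $h(E)\ll_n(\deg W)^{1/n}$, as required.
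\end{proof}

\section{An interpolation by theta functions}\label{theta}

Here we prove Proposition \ref{tube}. The idea is that theta functions can prescribe long jets at points whose images under $y$ are far apart. The degree of $W$ then limits the number of such points on $W$. We drop the index $v$.

\begin{proof}[Proof of Proposition \ref{tube}]
Fix an integer $R\ge\varrho$. Choose a maximal family of points $x_1,\dots,x_J\in(\C_v^*)^n$ lying over $W$ such that
\begin{equation}\label{sep}
|y(x_i)+p-y(x_j)|\ge\varrho\quad\text{for all }p\in R\Z^n,\text{ unless }i=j\text{ and }p=0.
\end{equation}
In $\R^n/R\Z^n$, the balls of radius $2\varrho$ around the $y(x_j)$ cover the preimage of our neighbourhood. So its Haar measure is at most $J(4\varrho)^n/(R^n\sqrt{\delta_1\cdots\delta_n})$. It therefore suffices to prove that
\begin{equation}\label{count}
J\,(\varrho/32)^m\sqrt{\delta_1\cdots\delta_m}\le R^n\deg_\cL W.
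\end{equation}

\emph{The theta functions.} The abelian variety $A=(\mathbb G_m/q^{R\Z})^n$ is an \'etale cover of $E^n$ of degree $R^n$ over $\C_v$. Let $W'\subset A$ be the preimage of $W$, which may be reducible. Let $\kappa$ be a large integer. Below, the constants in $O(\cdot)$ may depend on all the data fixed so far, but not on $\kappa$, on $p$, or on the multi-indices.

For $p\in\R^n$ put $p^*=(\delta_sp_s)_s$. For $p\in R\Z^n$ and a function $F$ on $(\C_v^*)^n$, put
$$(U_pF)(z)=q^{\kappa|p|^2}z^{2\kappa p^*}F(q^pz),\qquad\|F\|(z)=|F(z)|\,e^{-\kappa\ell|y(z)|^2}.$$
Then $U_pU_{p'}=U_{p+p'}$ and $\|U_pF\|(z)=\|F\|(q^pz)$. The analytic functions fixed by all the $U_p$ are the sections of $\mathcal N^{\otimes\kappa}$, for a line bundle $\mathcal N$ on $A$ numerically equivalent to the pull-back of $\cL^{\otimes2}$. If $F$ is a Laurent polynomial, then $\sum_pU_pF$ converges to such a section.

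For each $j$, let $F_j$ be a constant multiple of a monomial with exponent $-2\kappa y(x_j)^*+O(1)$, normalized by $\|F_j\|(x_j)=1$. Then
\begin{equation}\label{peak}
\log\|F_j\|(z)=-\kappa\ell\,|y(z)-y(x_j)|^2+O(|y(z)-y(x_j)|).
\end{equation}

\emph{The jets.} Put $\gamma_s=\sqrt{\min(\delta_s,\delta_m)}$. Put $b_s=1$ if $v$ is finite, and $b_s=\lfloor\sqrt{\delta_s}/\gamma_s\rfloor$ if $v$ is archimedean. As local coordinates at $x_j$ we take
$$t_{j,s}=(z_s/x_{j,s})^{b_s}-1,\qquad1\le s\le n.$$
The \emph{weight} of a monomial $t_j^\alpha$ is $\sum_s\alpha_s/\gamma_s$. Put $\tau=\kappa\varrho/16$. The \emph{jet} of a section $F$ at $x_j$ is the expansion of $F/F_j$ in the $t_{j,s}$, modulo the monomials of weight greater than $\tau$.

We claim that, for large $\kappa$, the jets at $x_1,\dots,x_J$ can be prescribed arbitrarily. For each $j$ and each $\alpha$ of weight at most $\tau$, consider the section
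$$\sum_{p\in R\Z^n}U_p(F_j\,t_j^\alpha).$$
In its jet at $x_j$, the term $p=0$ contributes exactly $t_j^\alpha$. Consider any other contribution, that of a term $p$ to the jet at $x_i$. Put $w=y(x_i)+p-y(x_j)$ and $D=|w|$. By \eqref{sep}, $D\ge\varrho$. We show that every coefficient of this contribution has absolute value at most
\begin{equation}\label{small}
\exp\big(-\tfrac12\kappa\ell D^2+O(D)\big).
\end{equation}

The quotient $U_pF_j/F_i$ is a constant times a monomial. So the contribution is the truncation of
\begin{equation}\label{term}
c\,\prod_s(1+t_{i,s})^{g_s/b_s}\prod_s\big(c_s(1+t_{i,s})-1\big)^{\alpha_s}.
\end{equation}
Here the $g_s=2\kappa\delta_sw_s+O(1)$ are integers. By \eqref{peak}, $\log|c|=-\kappa\ell D^2+O(D)$. Since $b_s\gamma_s\le\sqrt{\delta_s}$, we also have $|c_s|=e^{-b_s\ell w_s}\le e^{\ell D/\gamma_s}$.

If $v$ is finite, the first product has integer coefficients. The coefficients of the second are bounded by $e^{\tau\ell D}$. As $\tau\le\kappa D/16$, we get \eqref{small}.

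If $v$ is archimedean, then $\sqrt{\delta_s}/b_s\le2\sqrt{\delta_m}$, and by hypothesis $n\sqrt{\delta_m}\le\ell D$. Hence
$$\sum_s|g_s|/b_s\le4\kappa n\sqrt{\delta_m}\,D+O(1)\le4\kappa\ell D^2+O(1).$$
On the polydisc $|t_{i,s}|\le1/32$, the first product in \eqref{term} is therefore at most $\exp(\frac14\kappa\ell D^2+O(1))$. A multi-index of weight at most $\tau$ has length at most $\tau\sqrt{\delta_m}\le\tau\ell D/2$. So the second product is at most $3^{\tau\ell D/2}e^{\tau\ell D}$, and Cauchy's inequalities cost a factor of at most $32^{\tau\ell D/2}$. These two bounds have product at most $e^{4\tau\ell D}\le\exp(\frac14\kappa\ell D^2)$. This proves \eqref{small}.

The sum of \eqref{small} over $p$ is exponentially small in $\kappa$, while the number of pairs $(j,\alpha)$ is polynomial in $\kappa$. So the square matrix of the jets of our sections tends to the identity in operator norm. For large $\kappa$ it is invertible, and the claim follows.

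\emph{The count.} Let $I_j$ be the ideal of $W'$ in $\C_v[[t_j]]$, and let $\mathfrak a_j$ be the ideal generated by the monomials of weight greater than $\tau$. By the claim,
$$\sum_j\dim\C_v[[t_j]]/(I_j+\mathfrak a_j)\le h^0(W',\mathcal N^{\otimes\kappa})=\frac{(2\kappa)^m}{m!}\big(R^n\deg_\cL W+o(1)\big).$$

Order the monomials by weight, and then lexicographically. The lowest monomials of the elements of $I_j$ generate a monomial ideal of dimension $m$. So there is a set of $m$ variables such that no monomial in these variables is the lowest monomial of an element of $I_j$. The monomials in these variables of weight at most $\tau$ are then linearly independent modulo $I_j+\mathfrak a_j$. Their number is at least the volume of the corresponding simplex, hence at least
$$\frac{\tau^m\gamma_1\cdots\gamma_m}{m!}=\frac{\tau^m\sqrt{\delta_1\cdots\delta_m}}{m!}.$$
Letting $\kappa$ tend to infinity, we obtain \eqref{count}.
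\end{proof}

\section{Appendix: the exponent over function fields}

Let $F$ be an algebraically closed field. We now work over the algebraic closure of $F(t)$, with its usual height.

\begin{propo}
Over this field, inequality \eqref{second} holds under the hypotheses of Theorem \ref{uno}. In particular, if $V$ is transverse of codimension $k\ge1$ in $E^n$, then
$$\mu_{\cO_n}(V)\gg_n\frac{h(E)}{(\deg_{\cO_n}V)^{2/k}}.$$
If $F$ has positive characteristic, the exponent $2/k$ cannot be lowered, for any $1\le k<n$.
\end{propo}

\begin{proof}
We may assume that $h(E)>0$. Then $\End(E)=\Z$, all places of $S$ are finite, and $h(E)=\sum w_v\ell_v$. Inequality \eqref{zhang} holds by \cite[\S4]{Gu}. Theorem \ref{hodge} (1) follows from the Hodge index theorem on fibred surfaces, by passing to the limit over models. Theorem \ref{hodge} (2) was used only for the archimedean places. The remaining steps of the proof of \eqref{second} do not depend on the characteristic, and they apply with the archimedean cases omitted.

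Suppose now that $F$ has characteristic $p$. Fix a curve $E_0$ with $h(E_0)>0$, and a transverse $V_0\subset E_0^n$ of codimension $k$. For a power $Q$ of $p$, let $E=E_0^{(Q)}$ be the Frobenius twist, and let $\pi:E^n\to E_0^n$ be the Verschiebung. Then $\pi^*\cO_n$ is numerically equivalent to $\cO_n^{\otimes Q}$. An irreducible component $V$ of $\pi^{-1}(V_0)$ is transverse, and
$$h(E)=Q\,h(E_0),\qquad\mu_{\cO_n}(V)=Q^{-1}\mu_{\cO_n}(V_0),\qquad\deg_{\cO_n}V\le Q^k\deg_{\cO_n}V_0.$$
So, for every $\beta<2/k$, the quantity $\mu_{\cO_n}(V)(\deg_{\cO_n}V)^\beta/h(E)$ tends to $0$ as $Q\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} C. Birkenhake and H. Lange, \emph{Complex Abelian Varieties}, second edition, Springer, 2004.

\bibitem{CL} A. Chambert-Loir, \emph{Heights and measures on analytic spaces. A survey of recent results, and some remarks}, arXiv:1001.2517.

\bibitem{CVV} S. Checcoli, F. Veneziano and E. Viada, \emph{A sharp Bogomolov-type bound}, New York J. Math. 18 (2012), 891--910.

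\bibitem{DP} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des puissances des courbes elliptiques}, Int. Math. Res. Pap. 2007, Art. ID rpm006.

\bibitem{Gal} A. Galateau, \emph{Une minoration du minimum essentiel sur les vari\'et\'es ab\'eliennes}, Comment. Math. Helv. 85 (2010), 775--812.

\bibitem{GGK} Z. Gao, T. Ge and L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem{Gu} W. Gubler, \emph{The Bogomolov conjecture for totally degenerate abelian varieties}, Invent. Math. 169 (2007), 377--400.

\bibitem{HP} P. Habegger and J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012), 1--27.

\bibitem{Jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem{LLY} A. Lin, F. Lu and J. W. Yap, \emph{Uniform height gaps in arbitrary characteristics}, arXiv:2610.11905.

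\bibitem{Ul} E. Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. 147 (1998), 167--179.

\bibitem{Via} E. Viada, \emph{A functorial lower bound for the essential minimum of varieties in a power of an elliptic curve}, arXiv:0908.3062.

\bibitem{Wi} R. Wilms, \emph{On arithmetic intersection numbers on self-products of curves}, J. Algebraic Geom. 31 (2022), 397--424.

\bibitem{YZ} X. Yuan and S. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017), 1123--1171; arXiv:1304.3538.

\bibitem{Zh93} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993), 171--193.

\bibitem{Zh95} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995), 281--300.

\bibitem{Zh98} S. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998), 159--165.

\end{thebibliography}

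\end{document}
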